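\documentclass[11pt,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dH}{\dot{\mathcal{H}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\ps}{\partial_s}
\newcommand{\dth}{\dot\theta}
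\newcommand{\jD}{\langle D\rangle}
\newcommand{\mez}{\tfrac12}
\newcommand{\les}{\lesssim}
\newcommand{\n}[1]{\Vert #1\Vert}
\newcommand{\nI}[1]{\Vert #1\Vert_{L^\infty}}

\title[Singularities for water waves with odd viscosity]
{On the formation of singularities for water waves with odd viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-dimensional irrotational water waves system with odd
viscosity, for arbitrary gravity and surface tension. We prove that smooth
waves break. For an open set of smooth initial data, the curvature of the free
surface becomes infinite at a finite time $T^*$, at the rate $(T^*-t)^{-1}$,
while the surface remains a graph of small slope. The initial surface can be
compactly supported and arbitrarily small in $C^{1,\alpha}$, $\alpha<2/5$.
We split the system into a focusing transport equation and a dispersive
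equation, and we symmetrize the latter in a domain which is only uniformly
Lipschitz.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with the breakdown of smooth solutions of the water waves
system for a fluid with odd viscosity.

Odd (or Hall) viscosity is the non-dissipative part of the viscosity tensor of
a planar fluid in which parity is broken~\cite{Av}. Its effect on a free
surface has been measured in colloidal chiral fluids~\cite{So}. In an
incompressible fluid it acts only through the boundary conditions. The
resulting equations for surface waves were derived in a weakly nonlinear regime
by Abanov, Can and Ganeshan~\cite{ACG}, and in fully nonlinear form by Abanov
and Monteiro~\cite{AM}.

A basic question is whether these waves can become singular. In~\cite{ACG} the
system is replaced, by a small angle approximation, with the chiral Burgers
equation, whose explicit multi-pole solutions blow up in finite time. This
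gives no information on the full system, since the approximation discards the
dependence of the equations on the geometry. The rigorous literature also
concerns asymptotic models. Granero-Belinch\'on and Ortega~\cite{GO} derived
three of them and studied their Cauchy problem, Liu and Ambrose~\cite{LA}
completed this study in Sobolev spaces, and traveling waves are constructed
in~\cite{AGG}. To our knowledge, no singular solution of the full system was
known. One could even expect odd viscosity to prevent steepening, because it
contributes a dispersive term of order $2$, stronger than the one due to
surface tension.

We prove that the full system does form singularities, and that odd viscosity
is their cause. At small scales it forces the surface to move like a wave front
in geometric optics, and fronts focus. The blow-up occurs for all values of
gravity and surface tension, it is stable, and we determine its time and its
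rate (see Theorem~\ref{T:main}).

Let us compare with what is known without odd viscosity. In the splash
singularities of Castro, C\'ordoba, Fefferman, Gancedo and
G\'omez-Serrano~\cite{CCFGG}, the surface touches itself but stays smooth.
Self-similar capillary waves which form a corner, and are asymptotic to a wedge
at infinity, were recently constructed in~\cite{CCGGP}. The singularity found
here is closer to wave breaking for the Whitham and Burgers--Hilbert equations
(see Constantin--Escher~\cite{CE}, Hur~\cite{Hur}, Saut--Wang~\cite{SW}). In
those equations, however, the dispersion is weaker than the nonlinear
transport, whereas here it is the leading term.

\subsection{The equations}
The fluid occupies the domain $\Omega(t)=\{(x,y)\in\R^2: y<\eta(t,x)\}$, with
free surface $\Sigma(t)$, and its velocity is $\nabla\phi$. We denote by $s$
the arc length on $\Sigma(t)$, increasing with $x$, and by
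$$
\theta=\arctan \eta_x,\qquad \kappa=\ps\theta,\qquad
U=\frac{\eta_t}{\sqrt{1+\eta_x^2}}
$$
the tangent angle, the curvature and the normal velocity of the surface. With
gravity $g$, surface tension $\sigma$ and odd viscosity $\nu/2\neq0$, the
system reads (see~\cite{AM} and \cite[\S2.1]{GO})
\begin{equation}\label{WW}
\left\{
\begin{aligned}
&\Delta\phi=0 &&\text{in }\Omega(t),\\
&\partial_n\phi=U &&\text{on }\Sigma(t),\\
&\partial_t\phi+\mez|\nabla\phi|^2+g\eta=\sigma\kappa+\nu\,\ps U
&&\text{on }\Sigma(t).
\end{aligned}
\right.
\end{equation}
The reflection $x\mapsto-x$ changes the sign of $\nu$. For $\nu>0$, replacing
$(\eta,\phi)(t)$ by $(\eta,\phi/\nu)(t/\nu)$ changes $(g,\sigma,\nu)$ into
$(g/\nu^2,\sigma/\nu^2,1)$. From now on we therefore take
$$
\nu=1,\qquad g\in\R,\qquad \sigma\in\R .
$$
Let $(V,B)$ be the trace of $\nabla\phi$ on $\Sigma(t)$. A solution on $[0,T)$
is called \emph{smooth} if $\eta,V,B$ belong to
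$C^\infty([0,T);H^\infty(\R))$ and $\phi_x-i\phi_y$ is the Cauchy integral of
its trace, which expresses that the fluid is at rest at infinity. The initial
data are $(\eta_0,U_0)\in H^\infty(\R)^2$. Functions on $\Sigma(t)$ are
regarded as functions of $s$.

\subsection{Main result}

\begin{theo}\label{T:main}
Let $g,\sigma\in\R$, $\Lambda\ge1$ and $\eps\in(0,1)$. For every sufficiently
small $\delta>0$ there are constants $M_*$ and $C$ with the following property.
Consider $(\eta_0,U_0)\in H^\infty(\R)^2$ such that
\begin{enumerate}
\item $\nI{\theta_0}\le\delta$ and
$\n{\theta_0}_{L^2}+\n{U_0+\sigma\theta_0}_{H^4}\le\Lambda$,
\item $M_0:=\sup (U_0\kappa_0)\ge M_*$,
\item $\nI{\kappa_0}\le\Lambda M_0$, \
$\n{\kappa_0}_{L^2}\le\Lambda M_0^{1/2}$ and
$\n{\ps^2\kappa_0}_{L^2}\le\Lambda M_0^{7/2}$.
\end{enumerate}
Then \eqref{WW} has a unique maximal smooth solution with these data. Its
lifespan $T^*$ is finite and, for $0\le t<T^*$,
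\begin{gather}
1-\eps\le (T^*-t)\sup (U\kappa)(t)\le1+\eps,\qquad
\frac{1}{C}\le (T^*-t)\nI{\kappa(t)}\le C,\label{rate}\\
\nI{\theta(t)}\le2\delta,\qquad \nI{U(t)}\le C,\qquad
\n{\nabla\phi(t)}_{L^\infty(\Omega(t))}\le C(T^*-t)^{-\eps}.\label{mild}
\end{gather}
In particular $|M_0T^*-1|\le\eps$.
\end{theo}

\begin{coro}\label{C:small}
Let $g,\sigma\in\R$ and $0<\alpha<2/5$. There are data
$(\eta_0,U_0)\in C_0^\infty(\R)^2$, arbitrarily small in
$C^{1,\alpha}\times C^{\alpha}$, for which the curvature blows up in an
arbitrarily short time.
\end{coro}

\begin{rema}
With strict inequalities, the assumptions define an open set of data for the
$H^4\times H^4$ topology on $(\theta_0,U_0)$. No symmetry and no Taylor sign
condition are required. When $g=\sigma=0$, the scaling invariant regularity for
$\eta$ is Lipschitz, so Corollary~\ref{C:small} shows that the lifespan is not
controlled by some norms which lie strictly above scaling.
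\end{rema}

\begin{rema}
We do not determine the limiting profile, and we say nothing about data which
are small in high Sobolev norms. The theorem concerns \eqref{WW}, in which the
vortical boundary layer has been replaced by an effective boundary condition.
This condition is not Galilean invariant, which is why $U$ itself appears
in~\eqref{rate}.
\end{rema}

\subsection{Plan of the paper}
Set
$$
W=U+\sigma\theta ,
$$
so that the right-hand side of the Bernoulli equation is $\ps W$. One expects
$W$ to be nearly constant at small scales. For a curve whose normal velocity is
a constant minus $\sigma\theta$, the curvature solves
$d\kappa/dt=U\kappa^2$ along characteristics, and this predicts~\eqref{rate}.
We treat this part of the dynamics by a Riccati argument as in~\cite{CE},
combined with an $H^3$ energy estimate as in~\cite{SW}.

The difficulty is to show that $W$ stays nearly constant up to time $T^*$. It
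solves a dispersive equation of order $2$ which involves the Dirichlet--Neumann
operator of a surface losing its regularity. An energy estimate with growth
rate $C\nI{\kappa}$ would lose an uncontrolled power of $T^*-t$. We need the
rate $C\delta\nI{\kappa}$. To obtain it we differentiate the equation along a
vector field $X$ for which $X\theta$ is much smaller than $\ps\theta$, and we
use a symmetrizer built on the exact Dirichlet--Neumann operator. Two devices
come from the low regularity theory of Alazard, Burq and Zuily~\cite{ABZ}: the
velocity is estimated through its Cartesian traces $V,B$, and the symmetrizer
is only differentiated along a vector field. The use of the tangent angle and
of the arc length goes back to~\cite{HLS,Am}.

Section~\ref{S:DN} is devoted to the Dirichlet--Neumann operator. In
Section~\ref{S:ref} we reformulate the system, and in Section~\ref{S:apriori}
we prove the \emph{a priori} estimates. We know of no published Cauchy theory
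for \eqref{WW}, so Section~\ref{S:Cauchy} establishes the local existence
result that we need, and then concludes the proofs.

\section{The Dirichlet--Neumann operator}\label{S:DN}

We write $\n{\cdot}_r$ for the norm of $H^r(\R)$ and
$\langle\cdot,\cdot\rangle$ for the real $L^2$ pairing. We denote by $H$ the
Hilbert transform, normalized by $H\partial=|D|$, and $\jD=(1+D^2)^{1/2}$.
The letter $\cF$ stands for non-decreasing functions.

\subsection{Definition and continuity}
Let $a,\theta\in L^\infty(\R)$ be small and let $z$ be a primitive of
$e^{a+i\theta}$. It parametrizes a Lipschitz graph. Set
$$
\cC(a,\theta)h(\alpha)=\frac1\pi\,\mathrm{p.v.}\!\int
\frac{z'(\alpha)\,h(\beta)}{z(\alpha)-z(\beta)}\,d\beta .
$$
We use the theorem of Calder\'on and Coifman--McIntosh--Meyer~\cite{Ca,CMM}:
for $1<p<\infty$ and $b$ Lipschitz, the operator with kernel
$(b(\alpha)-b(\beta))^n/(\alpha-\beta)^{n+1}$ has norm at most
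$C_p^{n+1}\nI{b'}^n$ on $L^p$. Expanding in powers of $b=z-\alpha$, we see that
$\cC$ is a holomorphic function of $(a,\theta)$ near $0$ in
$L^\infty(\R;\mathbf{C}^2)$, with values in the bounded operators on $L^p$, and
that $\cC(0,0)=H$.

We call $f\in L^2$ a \emph{holomorphic trace} if $f=z'\,F\circ z$, where $F$ is
a Cauchy integral
$$
F(\zeta)=\frac{1}{i\pi}\int\frac{\mu(\beta)}{\zeta-z(\beta)}\,d\beta,
\qquad \mu\in L^2,
$$
and the trace is taken from below. By the Plemelj formula this means
$f=(1-i\cC)\mu$. Cauchy's formula gives $\cC^2=-1$, and hence $f=-i\cC f$.
Define
\begin{gather*}
C_1=\mez\bigl(\cC(a,\theta)+\cC(a,-\theta)\bigr),\qquad
C_2=\tfrac1{2i}\bigl(\cC(a,\theta)-\cC(a,-\theta)\bigr),\\
\cH(a,\theta)=(1-C_2)^{-1}C_1 .
\end{gather*}
For real $(a,\theta)$, the operators $C_1,C_2$ are real and $\cC=C_1+iC_2$.

\begin{prop}\label{P:DN}
Let $2<p<\infty$. There is $\delta_0>0$ such that $\cH$ is bounded and
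holomorphic on the complex ball $\nI{a}+\nI{\theta}<4\delta_0$, with values in
the bounded operators on $L^2$, on $L^p$ and on $H^{-1/2}$. For real
$(a,\theta)$ the following holds.
\begin{enumerate}[(i)]
\item If $h,k\in L^2$ are real, then $h-ik$ is a holomorphic trace if and only
if $k=\cH h$. Moreover $\cH^2=-1$.
\item The operator $N=\cH\partial$ is symmetric.
\end{enumerate}
\end{prop}

\begin{proof}
The statements on $L^2$ and $L^p$ are clear since $C_2$ is small. If $f=h-ik$
is a holomorphic trace, the imaginary part of $f=-i\cC f$ reads
$k=C_1h+C_2k$, that is $k=\cH h$. Conversely, given $h$, set
$\mu=(1+C_2)^{-1}h$. Then $(1-i\cC)\mu=h-iC_1\mu$ is a holomorphic trace with
real part $h$. This proves the equivalence, together with the formula
$\cH=C_1(1+C_2)^{-1}$, which extends to complex $(a,\theta)$ by analyticity.
Applying the equivalence to $if$ gives $\cH^2=-1$.

An integration by parts gives $C_j\partial=-\partial C_j^t$, where $t$ denotes
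the transpose. So $C_1^t$ and $C_2^t$ are bounded and holomorphic as operators
on $H^1$, and $C_2^t$ is small. It follows that
$\cH^t=(1+C_2^t)^{-1}C_1^t$ is bounded and holomorphic on $H^1$ and that
$\cH\partial=-\partial\cH^t$. This is (ii), and the statement on $H^{-1/2}$
follows by duality and interpolation.
\end{proof}

From now on curves are parametrized by arc length and $\cH=\cH(0,\theta)$, so
that $N=\cH\ps$ is the Dirichlet--Neumann operator. Let $w=\ps(\phi|_\Sigma)$
be the tangential velocity. Then $V+iB=(w+iU)e^{i\theta}$. Both
$w-iU=(V-iB)z_s$ and $\ps(V-iB)$ are holomorphic traces, whence
\begin{equation}\label{traces}
U=\cH w,\qquad w=-\cH U,\qquad B_s=\cH V_s,\qquad V_s=-\cH B_s .
\end{equation}
Translation invariance gives $[\ps,\cH]=d\cH(0,\theta)\cdot(0,\kappa)$. By the
Cauchy estimates,
\begin{equation}\label{comm}
\n{[\ps,\cH]}_{L^2\to L^2}\le C\nI{\kappa},\qquad
\n{[\ps,[\ps,\cH]]}_{L^2\to L^2}\le C\bigl(\nI{\kappa}^2+\nI{\kappa_s}\bigr).
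\end{equation}

\subsection{Comparison with the Hilbert transform}
The next estimate, of a classical type (see~\cite{Am}), is only used in
Section~\ref{S:Cauchy}.

\begin{prop}\label{P:smooth}
Let $m\ge2$ be an integer and let $\theta\in H^m$ be complex valued, with
$\nI{\theta}<4\delta_0$. Then
$$
\n{(\cH-H)h}_m\le\cF(\n{\theta}_2)\n{\theta}_m\n{h}_1 .
$$
\end{prop}

\begin{proof}
In a commutator $[f,H]h$, the output frequency is at most the frequency of $f$.
Hence
\begin{equation}\label{Hankel}
\n{[f,H]h}_m\le C\n{f}_m\n{\hat h}_{L^1}\le C\n{f}_m\n{h}_1 .
\end{equation}
Set $\tilde h=e^{-i\theta}h$ and
$$
\rho(s,s')=\frac{z(s)-z(s')}{s-s'}=\int_0^1e^{i\theta(rs+(1-r)s')}\,dr .
$$
Integrating by parts, we find
$$
(\cC-H)h=[e^{i\theta},H]\tilde h+e^{i\theta}J,\qquad
J(s)=\frac1\pi\int\log\rho(s,s')\,\tilde h'(s')\,ds' .
$$
This identity and the analyticity of $\cC$ give
$\n{J}_0\le C\nI{\theta}\n{h}_0$. Let $1\le k\le m$. Since
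$|\int_0^1r^ke^{irb}dr|\le C/(1+|b|)$, Plancherel's formula at fixed $s-s'$
yields
$$
\n{\ps^k\rho}_{L^2(\R^2)}\le C\n{e^{i\theta}-1}_{k-1/2}\le C\n{\theta}_k .
$$
As $\rho$ is uniformly close to $1$, Moser's inequality in the variable $s$
gives the same bound for $\ps^k\log\rho$. Thus
$\n{\ps^kJ}_0\le C\n{\theta}_k\n{\tilde h}_1$. With \eqref{Hankel}, this proves
the desired estimate for $\cC-H$, hence for $C_1-H$ and $C_2$. We conclude by
writing $(\cH-H)h=(C_1-H)h+C_2\cH h$ and bounding $\n{\cH h}_1$
by~\eqref{comm}.
\end{proof}

\subsection{Commutation with a vector field}
Let $z(t,s)$ be a smooth family of curves with $z_s=e^{i\theta}$,
$\theta(t)\in H^\infty$ and $\nI{\theta}<\delta_0$. Given a real function
$e(t,s)$, bounded with all its derivatives, set
$$
X=\partial_t+e\,\ps,\qquad \lambda=e_s,\qquad \cX=X+\lambda,\qquad
\dth=X\theta,\qquad \dH=[\cX,\cH].
$$
The operator $\cX$ is the action of $X$ on densities. One has
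\begin{equation}\label{Leibniz}
\cX\ps=\ps X,\qquad \cX(fh)=(Xf)h+f\cX h,\qquad
\frac{d}{dt}\langle h,f\rangle=\langle\cX h,f\rangle+\langle h,Xf\rangle .
\end{equation}
We need two expressions for $\dH$. The first one is a form of the classical
shape derivative formula (see~\cite{La}).

\begin{prop}\label{P:shape}
Write $Xz=(\tilde\tau+iU)z_s$ with $\tilde\tau,U$ real. Then
\begin{equation}\label{shape}
\dH h=-N(\tilde\tau h+U\cH h)+\ps(\tilde\tau\cH h-Uh).
\end{equation}
Moreover $\dH=d\cH(0,\theta)\cdot(\lambda,\dth)$, and consequently
\begin{equation}\label{dH}
\begin{aligned}
\n{\dH}_{L^2\to L^2}+\n{\dH}_{H^{-1/2}\to H^{-1/2}}&\le C\nI{(\lambda,\dth)},\\
\n{[\ps,\dH]}_{L^2\to L^2}&\le C\nI{\ps(\lambda,\dth)}
+C\nI{\kappa}\nI{(\lambda,\dth)} .
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
Write $h-i\cH h=z_sF(t,z)$. Then
$$
\cX(h-i\cH h)=z_s(\partial_tF)(t,z)+\ps\bigl((\tilde\tau+iU)(h-i\cH h)\bigr).
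$$
Differentiating the Cauchy integral and integrating by parts, we see that
$\partial_tF$ is again a Cauchy integral. Formula \eqref{shape} is then
Proposition~\ref{P:DN}\,(i) applied to $z_s\partial_tF$.

Let $\chi$ be the flow of $X$, equal to the identity at time $t_0$. The
parametrization $z\circ\chi$ corresponds to the pair
$(\log\chi',\theta\circ\chi)$, and Proposition~\ref{P:DN}\,(i) shows that
$$
\cH(\log\chi',\theta\circ\chi)(\chi'\,h\circ\chi)=\chi'\,(\cH h)\circ\chi .
$$
Differentiating at $t=t_0$ gives the second expression. The bounds \eqref{dH}
follow from the Cauchy estimates and from translation invariance.
\end{proof}

\section{Reformulation of the equations}\label{S:ref}

\subsection{The system in arc length}
Parametrize $\Sigma(t)$ by $z(t,s)$ with $z_s=e^{i\theta}$. The identity
$z_{st}=z_{ts}$ shows that the tangential component of $z_t$ has derivative
$\kappa U$. After a time dependent shift of $s$, we may thus assume that
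\begin{equation}\label{zt}
z_t=(\sigma+\tau_0+iU)e^{i\theta},\qquad \tau_0=\int_{-\infty}^s\kappa U\,ds' .
\end{equation}

\begin{prop}\label{P:system}
As long as $\nI{\theta}<\delta_0$, smooth solutions of \eqref{WW} correspond to
solutions $(\theta,U)\in C^\infty([0,T);H^\infty)^2$ of
\begin{equation}\label{syst}
\left\{
\begin{aligned}
\theta_t&=W_s+\tau_0\theta_s,\\
U_t&=N\bigl(W_s-\mez(U^2+w^2)\bigr)-g\cH\sin\theta
-\ps\bigl((w-\sigma-\tau_0)U\bigr),
\end{aligned}
\right.
\end{equation}
where $W=U+\sigma\theta$ and $w=-\cH U$. Moreover the unknown
$\omega=\kappa-w$ satisfies
\begin{equation}\label{omega}
\omega_t=\ps(\tau_0\omega)+Q_s+g\sin\theta,\qquad Q=\mez(w^2-U^2)-\sigma w .
\end{equation}
\end{prop}

\begin{proof}
The first equation is the normal component of $z_{st}=z_{ts}$. By \eqref{zt},
the function $\psi=\phi(t,z)$ satisfies
$\psi_t=\phi_t+(\sigma+\tau_0)w+U^2$. So, up to a function of time which can be
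absorbed in $\phi$, the Bernoulli equation is equivalent to
\begin{equation}\label{wt}
w_t=\ps\bigl(W_s+(\sigma+\tau_0)w+\mez(U^2-w^2)\bigr)-g\sin\theta .
\end{equation}
Now $U_t=\cH w_t+[\partial_t,\cH]w$ and $\cH$ is invertible. Formula
\eqref{shape}, with $e=0$ and $\tilde\tau=\sigma+\tau_0$, shows that \eqref{wt}
is equivalent to the second equation in~\eqref{syst}.

Conversely, given a solution of \eqref{syst}, define $z$ by \eqref{zt}. The
first equation propagates the relation $z_s=e^{i\theta}$, and
$\operatorname{Im}z_t\in H^\infty$. Define $\phi_x-i\phi_y$ as the Cauchy
integral associated with the holomorphic trace $w-iU$. Then $\partial_n\phi=U$
and \eqref{wt} holds. Finally, \eqref{omega} is the difference between the
derivative of the first equation and~\eqref{wt}.
\end{proof}

Unlike the equation for $\kappa$, equation \eqref{omega} does not contain
$W_{ss}$. A similar combination of $\psi$ and $\theta$ appears in~\cite{AM} as
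a canonical variable.

\subsection{The equation for the derivative of $W$}
We now choose the vector field. Set
$$
\tau=U\theta+\mez\sigma\theta^2=W\theta-\mez\sigma\theta^2,\qquad
e=\tau-\tau_0,\qquad X=\partial_t+e\,\ps ,
$$
so that $\tilde\tau=\sigma+\tau$ in Proposition~\ref{P:shape}. The function
$\tau$ is a local substitute for $\tau_0$, and it is small when $\theta$ is.
Introduce
$$
Y=XW,\qquad v=w-\sigma-\tau .
$$
Then
\begin{equation}\label{basic}
\lambda=\theta W_s,\qquad \dth=W_s+\tau\kappa,\qquad
\tau_s=U\kappa+\lambda,\qquad X\tau=\theta Y+U\dth ,
\end{equation}
and the second equation in \eqref{syst} becomes
\begin{equation}\label{XU}
Y-\sigma\dth+\lambda U=\cX U
=N\bigl(W_s-\mez(U^2+w^2)\bigr)-g\cH\sin\theta-\ps(vU).
\end{equation}
The following classes serve to keep track of the remainders.

\begin{defi}
Let $\fB$ be the set of polynomials in $(U,w)$ whose coefficients are smooth
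functions of $\theta$. Let $\fP$ be the algebra of operators generated by $\cH$
and the multiplications by elements of $\fB$. Let $\fG$ be the set of finite
sums of terms $\cP\ps f$ with $\cP\in\fP$ and $f\in\fB$.
\end{defi}

Thus $W,V,B,\tau,v,Q$ belong to $\fB$, while $\kappa,\lambda,\dth$ belong to
$\fG$. By \eqref{shape} and \eqref{traces} we have $\dH\in N\fP+\ps\fP$ and
$\dH U\in\fG$. Since $\cX w=-\cH\cX U-\dH U$, it follows that
\begin{equation}\label{XUw}
XU-Y\in\fG,\qquad Xw+\cH Y\in\fG .
\end{equation}
By the chain rule,
\begin{equation}\label{Xf}
f\in\fB\quad\Longrightarrow\quad Xf=\cP Y+G\quad\text{with }\cP\in\fP,\ G\in\fG .
\end{equation}

\begin{prop}\label{P:Y}
One has $\cX Y=\cL Y+F$, where
\begin{align}
\cL h&=Nh_s-\tau h_s+N(v\cH h)-\ps(vh)-2\dH\cH h-\lambda h,\label{L}\\
F&=NG_1+\ps G_2+G_3+W_sG_4-N(\lambda W_s),\qquad G_j\in\fG .\label{F}
\end{align}
\end{prop}

\begin{proof}
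We apply $\cX$ to \eqref{XU}, and write $\equiv$ for equality modulo
$N\fG+\ps\fG+\fG+W_s\fG$. Note that $\dH G\equiv0$ for $G\in\fG$. For the
left-hand side, \eqref{Leibniz} and \eqref{basic} give
\begin{align*}
\cX\dth&=Y_s+(X\tau)\kappa+\tau\dth_s
=Y_s+\theta\kappa Y+\ps(\tau\dth)-\lambda\dth\equiv Y_s+\theta\kappa Y,\\
\cX(\lambda U)&=\theta UY_s+W_sX(\theta U)\equiv\theta UY_s+\lambda Y .
\end{align*}
For the right-hand side, set $f=W_s-\mez(U^2+w^2)$. Applying $\cH$ to
\eqref{XU} shows that $f_s-g\sin\theta+\cH Y\in\fG$. Also
$\cX\sin\theta\in\fG$ and $XW_s=Y_s-\lambda W_s$. Using \eqref{XUw}, we obtain
\begin{align*}
\cX(Nf-g\cH\sin\theta)&=NXf+\dH(f_s-g\sin\theta)-g\cH\cX\sin\theta\\
&\equiv N(Y_s-\lambda W_s-UY+w\cH Y)-\dH\cH Y,\\
-\cX\ps(vU)&=-\ps(UXv+vXU)\equiv\ps(U\cH Y+\theta UY-vY).
\end{align*}
Since $\sigma\theta\kappa Y+\ps(\theta UY)-\theta UY_s=\tau_sY$, these relations
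add up to
\begin{multline*}
\cX Y+N(\lambda W_s)\equiv NY_s+N(w\cH Y)-\ps(vY)+\sigma Y_s+\tau_sY\\
-\lambda Y-\dH\cH Y+\bigl\{\ps(U\cH Y)-N(UY)\bigr\}.
\end{multline*}
By \eqref{shape} with $h=\cH Y$, the term in braces equals
$$
-\dH\cH Y-N\bigl((\sigma+\tau)\cH Y\bigr)-\ps\bigl((\sigma+\tau)Y\bigr).
$$
Substituting this expression gives the result.
\end{proof}

\section{A priori estimates}\label{S:apriori}

In this section we consider a smooth solution of \eqref{syst} on $[0,T]$ whose
data satisfy the assumptions of Theorem~\ref{T:main}. We may assume that $\eps$
is smaller than a numerical constant. We use Proposition~\ref{P:DN} with
$p=2/\eps$, and we take $\delta<\delta_0/2$.

Define the characteristics by $\partial_tS(t,a)=-\tau_0(t,S(t,a))$ and
$S(0,a)=a$, and set
$$
M(t)=\sup_{a\in\R}\,U_0(a)\,\omega(t,S(t,a)).
$$
All quantities are compared with powers of $M=M(t)$. We consider the bounds
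\begin{gather}
\begin{gathered}
M\ge\mez M_0,\qquad \nI{\theta}\le2\delta,\qquad
\n{\theta}_0+\n{W}_{3/4}\le2\Lambda,\\
\sup_a|U(t,S(t,a))-U_0(a)|\le\delta,
\end{gathered}\label{B1}\\
\nI{\kappa}\le3\Lambda M,\qquad \n{\kappa}_0\le M^{1/2+\eps},\qquad
\n{\kappa_{ss}}_0\le M^{7/2+\eps},\label{B2}\\
\n{W}_{3/2}\le M^{0.3},\qquad \n{W}_3\le M^{3.3},\label{B3}\\
\n{Y}_{-1/2}\le M^{0.3},\qquad \n{Y}_{3/2}\le M^{4.3}.\label{B4}
\end{gather}
By interpolation, the last two lines imply
\begin{equation}\label{interp}
\n{W}_{r+2}\le M^{1.3+2r}\quad(-\mez\le r\le1),\qquad
\n{Y}_r\le M^{1.3+2r}\quad(-\mez\le r\le\tfrac32).
\end{equation}
The purpose of the section is the following statement.

\begin{prop}\label{P:apriori}
If $\delta$ is small enough, and then $M_*$ is large enough, the inequalities
\eqref{B1}--\eqref{B4} hold strictly at $t=0$. If they hold on $[0,T]$, then
they hold strictly on $[0,T]$, and on this interval
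\begin{equation}\label{Riccati}
\frac{dM}{dt}=(1+O(\delta))M^2\ \text{ a.e.},\qquad
\sup(U\kappa)=(1+O(\delta))M,\qquad \nI{w}=O(M^\eps).
\end{equation}
\end{prop}

\begin{nota}
The constants in $\les$ and $O(\cdot)$ depend on $g,\sigma,\Lambda,\eps$, but
not on $\delta$, $M_0$ or $T$. We write $A\prec A'$ if $A\les M^{n\eps}A'$ for
some numerical constant $n$. Only finitely many elements of $\fB,\fP,\fG$,
fixed by the equations, occur below. So there are finitely many such $n$, and
we take $\eps$ so small that $n\eps<1/100$ for all of them. Since $M_*$ is
chosen last, $A\prec M^{0.95}$ implies $A\le\delta M$. We also use the
semiclassical norms
$$
[h]_r=\n{(1+M^{-4}D^2)^{r/2}h}_{L^2}.
$$
For $r\ge0$ one has $\n{h}_r\le M^{2r}[h]_r$ and $[h_s]_r\le M^2[h]_{r+1}$.
Rescaling the product rule $H^1\cdot H^{1/2}\subset H^{1/2}$ gives
\begin{equation}\label{prod}
[fh]_{1/2}\les M[f]_1[h]_{1/2}.
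\end{equation}
\end{nota}

At $t=0$ we have $\n{w}_0\les1$ and, by \eqref{comm}, $\n{w_s}_0\les M_0$.
Hence $\nI{w}\les M_0^{1/2}$ and $M(0)=M_0+O(M_0^{1/2})$. It follows that
\eqref{B1}--\eqref{B3} hold strictly at $t=0$. For \eqref{B4} this is checked
after Lemma~\ref{L:ell}.

\subsection{Nonlinear estimates}
In this paragraph the time is fixed and only \eqref{B1}--\eqref{B3} are
assumed.

\begin{lemm}\label{L:NL}
\begin{enumerate}[(i)]
\item One has $\nI{w}\les M^\eps$. If $f\in\fB$, then $\nI{f}\prec1$ and
$\n{\ps^kf}_0\prec M^{3k/2-1}$ for $k=1,2,3$.
\item If $\cP\in\fP$, then $\n{\cP h}_{1/2}\prec M^{3/4}\n{h}_{1/2}$, and
$[\cP h]_r\prec[h]_r$ for $0\le r\le2$.
\item If $G\in\fG$, then $\n{G}_r\prec M^{(1+3r)/2}$ for $0\le r\le2$. In
particular
$$
\n{G}_{1/2}+\nI{G}\prec M^{5/4},\qquad \nI{G_s}\prec M^{11/4},\qquad
[G]_2\prec M^{1/2}.
$$
\item One has $\nI{\tau}\les\delta$ and $\n{W}_1+\nI{e}\les M^{0.1}$. For
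$f\in\{W_s,\lambda\}$,
$$
\nI{f}\prec M^{0.3},\qquad \n{f}_1\prec M^{1.3},\qquad
\n{fh}_{\pm1/2}\prec M^{0.8}\n{h}_{\pm1/2}.
$$
\item One has $\nI{\dth}\les\delta M$, \
$\n{\dH h}_{-1/2}\les\delta M\n{h}_{-1/2}$ and
$[\dH h]_{1/2}\prec M[h]_{1/2}$.
\end{enumerate}
\end{lemm}

\begin{proof}
(i) For $f=\theta,W,U$ the bounds follow from \eqref{B1}--\eqref{B3} by
interpolation, and so does $\nI{\kappa_s}\prec M^{11/4}$. Since $U$ is bounded
in $L^2\cap L^\infty$, the function $w=-\cH U$ is bounded in $L^2\cap L^p$.
Also $\n{w_s}_0\les M$ by \eqref{comm}. Therefore
$$
\nI{w}\les\n{w}_{L^p}^{p/(p+2)}\n{w_s}_0^{2/(p+2)}\les M^\eps .
$$
To estimate the derivatives of $w$ we pass through $V$ and $B$. From
$B=U/\cos\theta+V\tan\theta$ and Moser's inequalities we get
$$
\n{\ps^kB}_0\les\delta\n{\ps^kV}_0+\n{\ps^kU}_0+M^\eps\n{\ps^k\theta}_0 .
$$
On the other hand, \eqref{traces} and \eqref{comm} give
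$\n{V_s}_0\les\n{B_s}_0$ and
\begin{align*}
\n{\ps^2V}_0&\les\n{\ps^2B}_0+M\n{B_s}_0,\\
\n{\ps^3V}_0&\les\n{\ps^3B}_0+M\n{\ps^2B}_0+M^3\n{B_s}_0 .
\end{align*}
For $\delta$ small, the bounds for $V$ and $B$ follow successively for
$k=1,2,3$. Moser's inequalities then give them for
$w=V\cos\theta+B\sin\theta$ and for every $f\in\fB$.

(ii), (iii) By (i), $\nI{f_s}\prec M^{5/4}$ and $\nI{f_{ss}}\prec M^{11/4}$ for
$f\in\fB$. Together with \eqref{comm}, this shows that the $k$-fold commutator
of $\ps$ with a generator of $\fP$ has norm $\prec M^{3k/2}$ on $L^2$, for
$k=0,1,2$. By the Leibniz rule the same holds for every $\cP\in\fP$. Both
statements follow by interpolation.

(iv) The bound for $\tau$ is clear. Interpolating between $H^{3/4}$ and
$H^{3/2}$ gives the bound for $\n{W}_1$, and
$e=\int_{-\infty}^s\theta W_s\,ds'$. Next,
$\nI{W_s}\les\n{W}_{3/2+\eps}\prec M^{0.3}$ and $\n{W}_2\le M^{1.3}$ by
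\eqref{interp}, and the same bounds follow for $\lambda=\theta W_s$. The last
estimate is obtained by interpolating the multiplication by $f$ between $L^2$
and $H^1$, and by duality.

(v) This follows from $\dth=W_s+\tau\kappa$, from \eqref{dH}, and from (iii)
applied to $\lambda$ and $\dth$.
\end{proof}

\begin{lemm}\label{L:ell}
One has $W_{ss}=-\cH Y+G+g\sin\theta$, where $G\in\fG$ and
$\n{G}_{-1/2}\prec M^{1/4}$.
\end{lemm}

\begin{proof}
By \eqref{XU}, the identity holds with
$$
G=\mez\ps(U^2+w^2)-\cH\bigl(\ps(vU)+(\theta U-\sigma)W_s-\sigma\tau\kappa\bigr).
$$
Observe that
$\tau\kappa=\ps(\mez W\theta^2-\tfrac16\sigma\theta^3)-\mez\theta^2W_s$. So, up
to factors $\cH$, the function $G$ is a sum of terms of two kinds. The terms
$fW_s$ with $f\in\fB$ are $\prec M^{0.1}$ in $L^2$. The other terms are of the
form $\ps f$ with $f\in\fB$ and $\n{f}_0\prec1$. For these
$\n{f}_1\prec M^{1/2}$, hence $\n{f}_{1/2}\prec M^{1/4}$.
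\end{proof}

At $t=0$ we have $\n{W}_4\le\Lambda$. The two lemmas then give
$[Y]_2\prec M^{1/2}$ and
\begin{equation}\label{Y0}
\n{Y(0)}_{-1/2}\prec M(0)^{1/4},\qquad \n{Y(0)}_{3/2}\prec M(0)^{7/2}.
\end{equation}
So \eqref{B4} holds strictly at $t=0$. From now on we assume
\eqref{B1}--\eqref{B4} on $[0,T]$.

\subsection{Estimates for the curvature}

\begin{lemm}\label{L:Ric}
The estimates \eqref{Riccati} hold, and $\nI{\omega}\le2\Lambda M$.
\end{lemm}

\begin{proof}
Fix $a$. By \eqref{omega}, \eqref{B1} and Lemma~\ref{L:NL}, along the
characteristic issued from $a$ we have $U\kappa=U_0(a)\omega+O(\delta M)$ and
$$
\frac{d\omega}{dt}=U\kappa\omega+Q_s+g\sin\theta=U_0(a)\omega^2+O(\delta M^2).
$$
The function $M$ is Lipschitz, and the supremum which defines it is attained.
At a time where $M$ is differentiable, its derivative equals that of
$U_0(a)\omega$ for a maximizing $a$. This proves \eqref{Riccati}.

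The ratio $r=\omega(t,S(t,a))/M$ satisfies $|r(0)|<5\Lambda/4$, as well as
$U_0(a)r\le1$ and
$$
\frac{dr}{dt}=M\bigl(r(U_0(a)r-1)+O(\delta)\bigr).
$$
So $|r|$ decreases when $5\Lambda/4\le|r|\le3\Lambda/2$ and
$U_0(a)r\le3/4$. Hence $|r|$ can exceed $3\Lambda/2$ only if $U_0(a)r>0$ and
$|U_0(a)|>1/(2\Lambda)$. In that case $|r|\le1/|U_0(a)|<2\Lambda$.
\end{proof}

By \eqref{Riccati} we can use $M$ as a time variable. In particular
$\int_0^TM^b\,dt\les M_0^{b-1}$ for $b<1$. Gronwall's lemma takes the following
form. Let $a\ge0$ and $b$ be fixed exponents with $|a-b|\ge1/10$, and let
$y\ge0$ satisfy $y(0)\les M(0)^{\max(a,b)}$. Then
\begin{equation}\label{Gronwall}
y'\le(a+O(\delta))My+O(M^{b+1})\quad\Longrightarrow\quad
y\les M^{a+O(\delta)}+M^b .
\end{equation}

\begin{lemm}\label{L:kappa}
The inequalities \eqref{B2} are strict on $[0,T]$.
\end{lemm}

\begin{proof}
Recall that $\kappa=\omega+w$. The $L^\infty$ bound follows from
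Lemma~\ref{L:Ric}. Since $\n{w}_2\prec M^2$ and $\n{w}_0\les1$, it remains to
prove that
\begin{equation}\label{om2}
\n{\omega}_0\les M^{1/2+O(\delta)},\qquad
\n{\omega_{ss}}_0\les M^{7/2+O(\delta)},
\end{equation}
and to choose $\delta$ so small that the terms $O(\delta)$ are less than
$\eps/2$. Using \eqref{omega} and
$\ps\tau_0=U\kappa\le(1+O(\delta))M$, we find
$$
\frac{d}{dt}\n{\omega}_0\le(\mez+O(\delta))M\n{\omega}_0
+\n{Q_s+g\sin\theta}_0 .
$$
The last term is $\prec M^{1/2}$, so \eqref{Gronwall} gives the first bound.
Next,
$$
\mez\frac{d}{dt}\n{\omega_{ss}}_0^2=\int\Bigl(\tfrac52(\ps\tau_0)\omega_{ss}
+3(\ps^2\tau_0)\omega_s+(\ps^3\tau_0)\omega
+\ps^2(Q_s+g\sin\theta)\Bigr)\omega_{ss}\,ds .
$$
Write $\ps^2\tau_0=U\omega_s+r_1$ and $\ps^3\tau_0=U\omega_{ss}+r_2$, with
$$
r_1=U_s\omega+(Uw)_s,\qquad r_2=2U_s\omega_s+U_{ss}\omega+(Uw)_{ss}.
$$
We have $\nI{(U_s,\omega)}\les M$, and Lemma~\ref{L:NL} gives
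\begin{gather*}
\n{\omega_s}_0\prec M^2,\qquad \nI{\omega_s}\prec M^{11/4},\qquad
\n{\omega_{ss}}_0+\n{\ps^2(Q_s+g\sin\theta)}_0\prec M^{7/2},\\
\nI{r_1}\prec M^2,\qquad \n{r_2}_0\prec M^3 .
\end{gather*}
The contributions of $r_1$, of $r_2$ and of the source term are therefore
$\prec M^{15/2}$. Moreover
$$
\Bigl|3\int U\omega_s^2\omega_{ss}\,ds\Bigr|
=\Bigl|\int U_s\omega_s^3\,ds\Bigr|\prec M^{31/4}.
$$
What remains is $\int(\frac52U\kappa+U\omega)\omega_{ss}^2\,ds$. Hence
$$
\frac{d}{dt}\n{\omega_{ss}}_0^2\le(7+O(\delta))M\n{\omega_{ss}}_0^2+O(M^{7.8}),
$$
and \eqref{Gronwall} gives the second bound in~\eqref{om2}.
\end{proof}

\subsection{Symmetrization}
The first order terms of $\cL$ have coefficients $\tau$ and $v$, whose
derivatives are not $O(\delta M)$. They must therefore cancel exactly in the
energy estimate. Introduce
$$
K=N-\tau+P,\qquad P=\jD-|D| .
$$
The operator $P$ is of order $-1$ and $K$ is symmetric. By
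Proposition~\ref{P:DN}, the difference $K-\jD=(\cH-H)\ps-\tau$ has norm
$O(\delta)$ from $H^{1/2}$ to $H^{-1/2}$ and from $H^1$ to $L^2$. So $K$ is
invertible between these spaces, and
$$
E(h)=\langle K^{-1}h,h\rangle
$$
is uniformly equivalent to $\n{h}_{-1/2}^2$.

\begin{prop}\label{P:energy}
For every real $h\in C^1([0,T];H^\infty)$,
$$
\frac{d}{dt}E(h)\les\delta M\,E(h)+\n{\cX h-\cL h}_{-1/2}\,E(h)^{1/2}.
$$
\end{prop}

\begin{proof}
Set $\zeta=K^{-1}h$ and $k=(\tau-P)\zeta$, and write $E=E(h)$. Then
$\n{\zeta}_{1/2}^2\les E$ and
\begin{equation}\label{zeta}
N\zeta=h+k,\qquad \zeta_s=-\cH h-\cH k .
\end{equation}
The second identity shows that $\zeta\in H^\infty$. By \eqref{Leibniz},
$$
\frac{dE}{dt}=2\langle\cX h,\zeta\rangle-\langle(\cX K-KX)\zeta,\zeta\rangle .
$$
It suffices to prove that $\langle\cL h,\zeta\rangle$ and the last term are
$O(\delta ME)$.

\smallskip
\noindent{\sc Step 1.} Since $N-\tau$ is symmetric, the first two terms in
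\eqref{L} contribute
$$
\langle h_s,(N-\tau)\zeta\rangle=\langle h_s,h-P\zeta\rangle
=-\langle h_s,P\zeta\rangle=O(E).
$$
By \eqref{zeta}, the next two contribute
$$
\langle v\cH h,N\zeta\rangle+\langle vh,\zeta_s\rangle
=\langle\cH h,vk\rangle-\langle h,v\cH k\rangle ,
$$
because the two terms $\pm\langle v\cH h,h\rangle$ cancel. The functions $vk$
and $v\cH k$ are obtained by applying elements of $\fP$ to $\zeta$ and
$P\zeta$. By Lemma~\ref{L:NL}\,(ii), this contribution is $\prec M^{3/4}E$. The
last two terms in \eqref{L} contribute $O(\delta ME)$ by
Lemma~\ref{L:NL}\,(iv) and~(v).

\smallskip
\noindent{\sc Step 2.} Using \eqref{basic}, we compute
$$
\langle(\cX K-KX)\zeta,\zeta\rangle=\langle\dH\zeta_s,\zeta\rangle
-\langle U\dth+\lambda\tau,\zeta^2\rangle
-2\langle eP\zeta,\zeta_s\rangle-\langle Y,\theta\zeta^2\rangle .
$$
By Lemma~\ref{L:NL}, the first two terms are $O(\delta ME)$, and the third one
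is $\prec M^{0.3}E$ since $\n{eP\zeta}_1\les\nI{(e,\lambda)}\n{\zeta}_0$. For
the last term, $\n{Y}_{-1/4}\le M^{0.8}$ by \eqref{interp}, and
$\n{\zeta^2}_{1/4}\les\n{\zeta}_{1/2}^2$. By interpolation between $L^2$ and
$H^1$, the multiplication by $\theta$ has norm $\prec M^{1/8}$ on $H^{1/4}$. So
this term is $\prec M^{0.925}E$, which completes the proof.
\end{proof}

\subsection{Estimates for $Y$}
We apply Proposition~\ref{P:energy} first to $Y$, then to $\cX Y$.

\begin{lemm}\label{L:Y1}
One has $\n{Y}_{-1/2}\prec M^{1/4}$.
\end{lemm}

\begin{proof}
By Lemma~\ref{L:NL} we have $\n{G_j}_{1/2}\prec M^{5/4}$, \
$\n{W_sG_4}_0\prec M^{0.8}$ and $\n{\lambda W_s}_{1/2}\prec M^{1.1}$. Thus
\begin{equation}\label{F1}
\n{F}_{-1/2}\prec M^{5/4}.
\end{equation}
The result follows from Propositions~\ref{P:Y} and~\ref{P:energy}, from
\eqref{Y0}, and from \eqref{Gronwall} with $a=0$ and $y=E(Y)^{1/2}$.
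\end{proof}

\begin{lemm}\label{L:Y2}
One has $\n{Y}_{3/2}\prec M^{4.1}$.
\end{lemm}

\begin{proof}
By \eqref{shape} and $\tau h_s=\ps(\tau h)-\tau_sh$, we can write
\begin{equation}\label{Lform}
\cL=N\ps+N\cP_1+\ps\cP_2+G_0,\qquad \cP_1,\cP_2\in\fP,\quad G_0\in\fG .
\end{equation}
By \eqref{interp}, $[Y]_{3/2}\les M^{1.3}$. Hence
$\n{\cP_jY}_{1/2}\prec M^{2.3}$ and $\n{G_0Y}_0\prec M^{2.55}$. Set
$Y_2=\cX Y$. With \eqref{F1} we get
$\n{Y_2-\cH Y_{ss}}_{-1/2}\les M^{2.6}$. Consequently
\begin{equation}\label{ell2}
\n{Y}_{3/2}\les\n{Y_2}_{-1/2}+M^{2.6},\qquad
\n{Y_2(0)}_{-1/2}\prec M(0)^{7/2},
\end{equation}
where we used \eqref{Y0}. Now $\cX Y_2-\cL Y_2=[\cX,\cL]Y+\cX F$. We claim that
\begin{equation}\label{claim}
\n{[\cX,\cL]Y}_{-1/2}+\n{\cX F}_{-1/2}\les\delta M\n{Y}_{3/2}+A,
\qquad A\prec M^{5.1}.
\end{equation}
Given this, the lemma follows from Proposition~\ref{P:energy} with $h=Y_2$,
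from \eqref{ell2}, and from \eqref{Gronwall} with $a=0$.

\smallskip
\noindent{\sc Step 1.} Preliminary bounds. Let $\Gamma$ denote $N$ or $\ps$.
We have $[\cX,\ps]h=-\ps(\lambda h)$ and $[\cX,N]h=\dH h_s-N(\lambda h)$. So
Lemma~\ref{L:NL}\,(iv) and~(v) give
\begin{equation}\label{c1}
\n{[\cX,\Gamma]h}_{-1/2}\les\delta M\n{h}_{1/2}.
\end{equation}
If $f\in\fB$, then $[Xf]_{3/2}\prec M^{1.3}$ by \eqref{Xf}. The commutator of
$\cX$ with a generator of $\fP$ is either $\dH$ or the multiplication by such
an $Xf$. Using \eqref{prod} and Lemma~\ref{L:NL}\,(ii) and~(v), we deduce
\begin{equation}\label{c2}
\bigl[[\cX,\cP]h\bigr]_{1/2}\prec M^{2.3}[h]_{1/2},\qquad \cP\in\fP .
\end{equation}
Since $\cX(\cP f_s)=[\cX,\cP]f_s+\cP\ps Xf$, it follows that
\begin{equation}\label{c3}
[\cX G]_{1/2}\prec M^{3.3},\qquad G\in\fG .
\end{equation}

\smallskip
\noindent{\sc Step 2.} The commutator. We take the terms of \eqref{Lform} in
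turn. First,
$$
[\cX,N\ps]Y=[\cX,N]Y_s-N(\lambda Y_s)-N(\lambda_sY).
$$
The first two terms are $O(\delta M\n{Y}_{3/2})$ in $H^{-1/2}$. For the third,
$\n{\lambda}_1\prec M^{1.3}$ and $\n{\lambda}_2\prec M^{3.5}$ give
$[\lambda_s]_1\prec M^{1.5}$, so that by \eqref{prod}
$$
\n{\lambda_sY}_{1/2}\les M^2[\lambda_s]_1[Y]_{1/2}\prec M^{4.8}.
$$
Next, by \eqref{c1} and \eqref{c2},
$$
\n{[\cX,\Gamma\cP_j]Y}_{-1/2}\les M\n{\cP_jY}_{1/2}
+M\bigl[[\cX,\cP_j]Y\bigr]_{1/2}\prec M^{4.6}.
$$
Finally $[\cX,G_0]Y=(\cX G_0-\lambda G_0)Y$. The embeddings
$L^{4/3}\subset H^{-1/2}$ and $H^{1/4}\subset L^4$, with \eqref{c3} and
\eqref{interp}, give
$$
\n{[\cX,G_0]Y}_{-1/2}\les\n{\cX G_0-\lambda G_0}_0\n{Y}_{1/4}
\prec M^{3.3+1.8}=M^{5.1}.
$$

\smallskip
\noindent{\sc Step 3.} The source term. By \eqref{c1} and \eqref{c3}, the terms
$\cX NG_1$, $\cX\ps G_2$ and $\cX G_3$ are $\prec M^{4.3}$ in $H^{-1/2}$. The
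term
$$
\cX(W_sG_4)=(Y_s-\lambda W_s)G_4+W_s\cX G_4
$$
is $\prec M^{3.3+1.25}$ in $L^2$. For $\cX N(\lambda W_s)$ we use \eqref{c1}
and the identity
$$
\cX(\lambda W_s)=2\lambda Y_s+W_s^2\dth-\lambda^2W_s .
$$
By Lemma~\ref{L:NL}\,(iv) and \eqref{B4}, the right-hand side is
$\prec M^{0.8+4.3}=M^{5.1}$ in $H^{1/2}$. This proves~\eqref{claim}.
\end{proof}

\subsection{Back to the original unknowns}
Lemmas~\ref{L:Y1} and~\ref{L:Y2} show that \eqref{B4} is strict, and by
interpolation they give $\n{Y}_0\les M^{1.25}$ and $\n{Y}_1\les M^{3.2}$.
Lemma~\ref{L:ell} and \eqref{comm} then yield
$$
\n{W}_{3/2}\prec M^{1/4},\qquad \n{W}_3\les M^{3.2},
$$
so \eqref{B3} is strict. The next lemma completes the proof of
Proposition~\ref{P:apriori}.

\begin{lemm}
The inequalities \eqref{B1} are strict on $[0,T]$.
\end{lemm}

\begin{proof}
The first one is strict because $M$ increases. Since $W_t=Y-eW_s$, we have
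$\n{W_t}_{-1/2}\les M^{0.3}$. The set of times where $m\le M\le2m$ is an
interval of length $O(1/m)$. For $t,t'$ in this interval,
$$
\n{W(t)-W(t')}_{-1/2}\les m^{-0.7},\qquad \n{W(t)-W(t')}_{3/2}\les m^{0.3},
$$
and hence $\n{W(t)-W(t')}_{3/4}\les m^{-3/40}$. Summing over $m=2^jM(0)$, we
obtain
$$
\n{W(t)-W(0)}_{3/4}\les M_0^{-3/40}.
$$
Along a characteristic, $d\theta/dt=W_s=O(M^{0.4})$ and
$\partial_tS=e-\tau=O(M^{0.1})$. Also $\n{\theta_t}_0\les M^{0.7}$ by
\eqref{syst}. Integrating in time, we find
$$
|\theta(t,S(t,a))-\theta_0(a)|+|S(t,a)-a|+\n{\theta(t)-\theta_0}_0
\les M_0^{-0.3}.
$$
Finally $U=W-\sigma\theta$, the space $H^{3/4}$ embeds in $L^\infty$, and
$\nI{W_s(0)}\les1$. Therefore $|U(t,S(t,a))-U_0(a)|\les M_0^{-3/40}$. The lemma
follows by taking $M_*$ large.
\end{proof}

\section{The Cauchy problem and the blow-up}\label{S:Cauchy}

\subsection{Local existence}

\begin{prop}\label{P:LWP}
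Let $(\theta_0,U_0)\in(H^\infty)^2$ with $\nI{\theta_0}<\delta_0$. Then
\eqref{syst} has a unique solution in $C^\infty([0,T];H^\infty)^2$ with
$\nI{\theta}<\delta_0$, where $T>0$ depends only on an upper bound for
$\n{(\theta_0,U_0)}_3$ and a lower bound for $\delta_0-\nI{\theta_0}$.
\end{prop}

\begin{proof}
We use Bony's paraproduct $T_a$ and the following standard facts
(see~\cite[\S2]{ABZ}). The operator $T_a$ is of order $0$ if $a\in L^\infty$,
and of order $1$ if $a\in L^1+L^\infty\subset C_*^{-1}$. The commutator
$[|D|\ps,T_a]$ is of order $1$ if $a\in W^{1,\infty}$. Lastly
$\n{af-T_af}_m\le C\n{a}_m\n{f}_1$ for $m\ge1$.

Let $u=(\theta,W)$. For an integer $m\ge3$, we denote by $O_m$ any term whose
$H^m$ norm is at most $\cF(\n{u}_3)\n{u}_m$.

\smallskip
\noindent{\sc Step 1.} Reduction. By \eqref{traces},
$$
VNV+BNB=VB_s-BV_s=wU_s-Uw_s+\kappa(U^2+w^2).
$$
Using this identity and $U^2+w^2=V^2+B^2$, we rewrite \eqref{syst} as the case
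$\gamma=0$ of
\begin{equation}\label{reg}
\left\{
\begin{aligned}
&\theta_t-\gamma\theta_{ss}=\tau_0\theta_s+W_s,\\
&W_t-\gamma W_{ss}=|D|W_s-cW_s-q^2\theta_s+R,
\end{aligned}
\right.
\end{equation}
where $q=w-\sigma$, \ $c=2q-\tau_0$ and
$$
R=(\cH-H)W_{ss}+[V,\cH]V_s+[B,\cH]B_s-g\cH\sin\theta .
$$
By Proposition~\ref{P:smooth} and \eqref{Hankel}, the functions $w,V,B,R$ are
$O_m$. These bounds hold for complex $u$ with $\nI{\theta}<4\delta_0$, and the
dependence on $u$ is holomorphic. By the Cauchy estimates, $u\mapsto(w,R)$ is
thus Lipschitz from $H^m$ to $H^m$ on bounded subsets of
$\{\nI{\theta}\le\delta_0\}$.

For $\gamma\in(0,1]$, we include the skew-symmetric term $|D|W_s$ in the heat
semigroup. The remaining terms are locally Lipschitz from $H^m$ to $H^{m-1}$.
So \eqref{reg} has a local solution, given by the contraction principle, which
persists as long as $\n{u}_m$ stays bounded and $\nI{\theta}$ stays away
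from~$\delta_0$.

\smallskip
\noindent{\sc Step 2.} Uniform estimates. We remove the two off-diagonal terms
by setting
$$
\vartheta=\theta-\jD^{-1}W,\qquad Z=W-T_{q^2}\jD^{-1}\vartheta .
$$
The norms $\n{u}_m$ and $\n{(\vartheta,Z)}_m$ are equivalent, with constants
depending only on $\n{u}_0$, because this quantity controls $q^2$ in
$L^1+L^\infty$. Since $1-\jD^{-1}|D|$ is of order $-2$,
$$
\vartheta_t-\gamma\vartheta_{ss}-\tau_0\vartheta_s=O_m .
$$
By \eqref{reg} and \eqref{dH} (with $e=0$), the function
$(\partial_t-\gamma\ps^2)q^2$ is bounded in $L^2$ by $\cF(\n{u}_3)$, and so is
$q^2$ in $W^{1,\infty}$. Hence
$$
(\partial_t-\gamma\ps^2)T_{q^2}\jD^{-1}\vartheta=O_m,\qquad
|D|\ps T_{q^2}\jD^{-1}\vartheta=q^2\theta_s+O_m ,
$$
and therefore
$$
Z_t-\gamma Z_{ss}-|D|Z_s+cZ_s=O_m .
$$
The coefficients $\tau_0$ and $c$ are real and bounded, and
$\n{\ps(\tau_0,c)}_{m-1}\le\cF(\n{u}_3)\n{u}_m$. The usual energy estimate for
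transport equations now gives, uniformly in $\gamma$,
$$
\frac{d}{dt}\n{(\vartheta,Z)}_m^2\le\cF(\n{u}_3)\n{(\vartheta,Z)}_m^2 .
$$
In addition $\n{u_t}_0+\nI{\theta_t}\le\cF(\n{u}_3)$. The case $m=3$ yields an
existence time $T$ as in the statement, independent of $\gamma$. Gronwall's
lemma then bounds every $H^m$ norm on $[0,T]$.

\smallskip
\noindent{\sc Step 3.} Contraction. Let $u_1,u_2$ be solutions bounded in
$H^5$, with parameters $\gamma_1,\gamma_2\in[0,1]$ and the same data. Their
difference solves the linear system obtained from \eqref{reg} by dropping $R$
and freezing $\gamma,\tau_0,c,q^2$ at their values for $u_1$. By Step~1, the
source terms are bounded in $H^3$ by
$C(\n{u_1-u_2}_3+|\gamma_1-\gamma_2|)$. The computation of Step~2, with $m=3$,
applies to this linear system and gives
$\n{u_1-u_2}_3\le C|\gamma_1-\gamma_2|$. This proves uniqueness. It also proves
convergence as $\gamma\to0$, in $H^3$ and then in every $H^m$ by interpolation.
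Smoothness in time follows from the equations.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
Let $[0,T^*)$ be the maximal interval on which \eqref{syst} has a smooth
solution with $\nI{\theta}<\delta_0$. By Proposition~\ref{P:apriori} and
continuity, \eqref{B1}--\eqref{B4} and \eqref{Riccati} hold on $[0,T^*)$. By
Propositions~\ref{P:system} and~\ref{P:LWP}, we obtain a smooth solution of
\eqref{WW}, and it is the only one with the given data.

Since $dM/dt\ge M^2/2$, the time $T^*$ is finite. If $M$ were bounded, then
$(\theta,U)$ would be bounded in $H^3$ by \eqref{B1}--\eqref{B3}, with
$\nI{\theta}\le2\delta<\delta_0$. Proposition~\ref{P:LWP} would then extend the
solution beyond $T^*$. So $M(t)\to\infty$ as $t\to T^*$, and integrating
\eqref{Riccati} from $t$ to $T^*$ gives
$$
(T^*-t)M(t)=1+O(\delta).
$$
Now $\sup(U\kappa)=(1+O(\delta))M$, \ $\nI{U}\les1$ and
$\nI{\kappa}\le3\Lambda M$. This proves \eqref{rate} for $\delta$ small, and in
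particular $T^*$ is the lifespan of the smooth solution of~\eqref{WW}. Finally
\eqref{mild} follows from \eqref{B1}, from $\nI{w}\les M^\eps$ and from the
maximum principle.\qed

\subsection{Proof of Corollary~\ref{C:small}}
Fix $W_0\in C_0^\infty(\R)$, as small as we wish, with $W_0(0)\neq0$. Fix also
a non-zero odd function $\Theta\in C_0^\infty(\R)$. For small $\ell>0$, set
$$
\theta_0(s)=\ell^{2/5}\Theta(s/\ell),\qquad U_0=W_0-\sigma\theta_0 .
$$
Since $\int\sin\theta_0\,ds=0$, this is the tangent angle of the graph of some
$\eta_0\in C_0^\infty(\R)$. As $\ell\to0$, we have $\theta_0\to0$ in $C^\alpha$
and $\eta_0\to0$ in $C^{1,\alpha}$. The function $\Theta'$ takes both signs, so
$$
\ell^{3/5}M_0\longrightarrow\max\bigl(W_0(0)\Theta'\bigr)>0 .
$$
Moreover
$$
\nI{\kappa_0}=O(\ell^{-3/5}),\qquad \n{\kappa_0}_{L^2}=O(\ell^{-1/10}),\qquad
\n{\ps^2\kappa_0}_{L^2}=O(\ell^{-21/10}).
$$
The assumptions of Theorem~\ref{T:main} therefore hold for all small $\ell$,
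with $\Lambda$ independent of $\ell$, and the curvature blows up at a time
$T^*=O(\ell^{3/5})$.\qed

\end{document}
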